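\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\theoremstyle{plain}
\newtheorem{mainthm}{\textsc{Theorem}}
\newtheorem{maincor}{\textsc{Corollary}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\DN}{\mathcal N}
\newcommand{\ispec}{\iota_{\mathrm{spec}}}
\newcommand{\io}{\iota^{\mathrm o}}
\newcommand{\ie}{\iota^{\mathrm e}}
\newcommand{\nuo}{\nu^{\mathrm o}}
\newcommand{\nue}{\nu^{\mathrm e}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}

\title{Linear instability for Stokes waves of arbitrary amplitude}
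\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Guided by the link between spectral flow and instability for periodic orbits of Lagrangian systems, we study periodic gravity water waves with no restriction on their amplitude.

For every depth, finite or infinite, we prove that all but finitely many waves on the global branch of Stokes waves are linearly unstable under transverse perturbations. We also prove that every Stokes wave close enough to stagnation is unstable under planar perturbations of its own period, and that the number of its growing modes tends to infinity as the speed at the crest tends to zero. Both results come from the spectral flow of a path of strongly indefinite quadratic forms parametrized by the growth rate.
\end{abstract}

\section{Introduction}

Periodic gravity waves of permanent form were described by Stokes in 1847, and their stability has been a central question in the theory of water waves since the work of Benjamin and Feir \cite{BF67}. Numerical studies give a clear picture. McLean \cite{McL82} found that small and steep waves alike are unstable under perturbations that vary along the crests. Tanaka \cite{Tan83} found that very steep waves are also unstable under planar perturbations with the period of the wave. This \emph{superharmonic} instability is associated with wave breaking, and Saffman \cite{Saf85} related its onset to an extremum of the energy. Further superharmonic modes were computed in \cite{LT97,KLSD23}, and their number is conjectured to grow without bound as the highest wave is approached; see \cite{KLSD23}.

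The instability proofs that we know for Stokes waves are perturbative and require small amplitude. We refer to \cite{BM95,NS23,BMV22} for the Benjamin--Feir instability and to \cite{HY23,BCMV24} for high-frequency instabilities. Transverse instability of small waves was proved by Creedon, Nguyen and Strauss \cite{CNS23} in deep water, and in \cite{CNS24,JRSY24} in finite depth apart from exceptional depths. At large amplitude the closest result is due to Lin \cite{Lin09} and concerns solitary waves. He obtained a growing mode on certain parts of the solitary branch, under an assumption on secondary bifurcations, by a parity argument.

This leaves two questions. Are Stokes waves unstable beyond the perturbative regime? Are all nearly extreme waves superharmonically unstable, with an unbounded number of growing modes? We answer the second affirmatively, and the first affirmatively up to finitely many waves on the global branch at each depth.

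Our starting point is the work of Portaluri, Wu and Yang \cite{PWY19} on periodic orbits of non-convex Lagrangians. They join a strongly indefinite second variation to a form which is non-degenerate for large values of a parameter. They evaluate the contribution of that end by a homotopy to constant coefficients, and read instability from the parity of the spectral flow. We follow this scheme with the growth rate as the parameter. The linearized water wave problem is not symmetric, but it becomes symmetric and strongly indefinite when composed with the reflection in a crest. The whole spectral flow, and not only its parity, then bounds the number of growing modes from below.

Several other ingredients have a history. Lower bounds by a difference of two Morse indices go back to Grillakis and Jones \cite{Gri88,Jon88} for Schr\"odinger equations. Indefinite symmetric operators depending on the growth rate were used by Lin and Strauss \cite{LS08} for plasmas. The divergence of the Morse index near the highest wave was discovered by Plotnikov \cite{Plo92}; see \cite{BDT00,Sha13} for periodic waves. The sign of the translation mode is a familiar tool in the steady theory; see for instance \cite{Koz24}. The analytic structure of the branch is due to Buffoni, Dancer and Toland \cite{BDT00,BT03}. We use it to carry the instability from the steep end of the branch back to all amplitudes, without computing any expansion.

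\subsection{Description of the problem and main results}

We consider an ideal irrotational fluid under gravity, without surface tension. Fix a conformal depth $h\in(0,\infty]$ and put $\T=\R/2\pi\Z$. Let $G$ be the Fourier multiplier with symbol $\tanh(h|n|)/|n|$, acting on functions on $\T$ of mean zero, where $\tanh\infty=1$.

A \emph{Stokes wave} is a symmetric steady wave with one crest and one trough per period. We describe it by a number $\mu>0$ and a smooth odd function $\theta$ on $\T$, with $0<\theta<\pi/2$ on $(0,\pi)$, which solve Nekrasov's equation
\begin{equation}\label{eq:nek}
\theta=G\Big(\frac{\sin\theta}{3A}\Big),\qquad A(\xi)=\frac1\mu+\int_0^\xi\sin\theta .
\end{equation}
Here $\xi$ is the velocity potential in the frame of the wave and $\theta$ is the downward inclination of the surface. Moreover $\mu=3g/q_c^3$, where $g$ is the gravity and $q_c$ is the fluid speed at the crest. The highest wave corresponds to $\mu=\infty$.

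The \emph{global branch} is the continuous path $(\mu_s,\theta_s)_{s\ge0}$ in $\R\times C^{1,1/2}(\T)$ given by analytic bifurcation theory. It has the following properties, which we verify for every $h$ in Appendix~\ref{app:branch}.
\begin{itemize}
\item[\bf(B1)] $(\mu_0,\theta_0)=(3\coth h,0)$, and $(\mu_s,\theta_s)$ is a Stokes wave for every $s>0$.
\item[\bf(B2)] Near each $s>0$ the path becomes real analytic after a homeomorphic change of parameter. Near $s=0$ it is the half $s\ge0$ of an analytic curve of solutions of \eqref{eq:nek} with $\theta_s=s\sin\xi+O(s^2)$.
\item[\bf(B3)] $\mu_s\to\infty$ as $s\to\infty$.
\end{itemize}

Let $y$ be the horizontal coordinate along the crests. A \emph{growing mode} with transverse wave number $k\ge0$ is a non-zero solution of the linearized water wave equations which has the period of the wave in the direction of propagation and depends on $(t,y)$ through $e^{\lambda t}\cos ky$, with $\lambda$ real and positive. The equations are written in \eqref{eq:lin} below. We denote by $U(k)$ the sum, over $\lambda>0$, of the dimensions of the corresponding solution spaces. If $U(k)\geq1$ for some $k$, the wave is linearly (indeed spectrally) unstable.

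\begin{mainthm}\label{thm:1}
Let $h\in(0,\infty]$. For all but finitely many $s>0$, the Stokes wave $(\mu_s,\theta_s)$ has a growing mode for every $k$ in a non-empty open subinterval of $(0,\infty)$. For all but countably many $s>0$, there is a sequence of such intervals tending to infinity.
\end{mainthm}

The second result concerns planar perturbations. It holds for every Stokes wave, whether or not it lies on the global branch.

\begin{mainthm}\label{thm:2}
Let $h\in(0,\infty]$. There is a constant $C_h$ such that every Stokes wave $(\mu,\theta)$ satisfies
\[
U(0)\ \ge\ \frac{1}{200}\log\mu-C_h .
\]
\end{mainthm}

The two ends of the branch are therefore free of exceptions.

\begin{maincor}
At every depth, all sufficiently small waves of the global branch are transversally unstable. All Stokes waves with $\mu$ large enough are superharmonically unstable, and the number of their growing modes tends to infinity with $\mu$.
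\end{maincor}

\begin{rem}
We do not prove that the finite exceptional set in Theorem~\ref{thm:1} is empty, and we do not discuss nonlinear instability. The logarithmic order in Theorem~\ref{thm:2} is the one suggested by Saffman's criterion and the formal theory of the almost highest wave \cite{LF78}. The constant $1/200$ is not optimized.
\end{rem}

The material is arranged as follows.

\tableofcontents

\subsection*{Notation}
\begin{itemize}
\item $\Sigma=\T\times(-h,0)$, with points $w=\xi+i\zeta$. Its \emph{top} is $\{\zeta=0\}$.
\item Function spaces are real. $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\T)$, and $H^1=H^1(\T)$.
\item $R$ is the reflection $(R\phi)(\xi)=\phi(-\xi)$. The superscripts $\mathrm o$ and $\mathrm e$ refer to odd and even functions.
\item A symmetric bilinear form $B[\phi,\chi]$ and its quadratic form $B[\phi]$ have the same name.
\item $x^+=\max(x,0)$, and $C$ is a positive constant that may change from line to line.
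\end{itemize}

\section{Water wave dynamics and variational framework}

In this section we recover the flow from Nekrasov's equation, linearize about it, and introduce the quadratic forms used in the rest of the paper.

\subsection{The steady flow and its linearization}

We first record the positivity properties of $G$. We write $G_\infty$ for $G$ when $h=\infty$.

\begin{lem}\label{lem:G}
Let $f\in L^2(\T)$ be odd, non-zero, and non-negative on $(0,\pi)$. Then $c\sin\xi\le Gf\le G_\infty f$ on $(0,\pi)$ for some $c>0$.
\end{lem}
\begin{proof}
$Gf$ is the trace on the top of the finite energy harmonic function on $(0,\pi)\times(-h,0)$ which has normal derivative $f$ on the top and vanishes on the rest of the boundary. The maximum principle gives $0\le Gf\le G_\infty f$. For the lower bound we may thus decrease $f$ and assume that it vanishes outside a small interval in $(0,\pi)$. The harmonic function is positive inside, and it extends by even reflection across the part of the top outside that interval. There its trace is positive, and Hopf's lemma shows that the trace has non-zero derivative at $0$ and $\pi$. Applying this to two disjoint closed intervals gives the bound on all of $(0,\pi)$.
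\end{proof}

Let $(\mu,\theta)$ be a Stokes wave. Testing \eqref{eq:nek} with $\sin\xi$ and using $\sin\theta/A<\mu\theta$ on $(0,\pi)$, we get
\begin{equation}\label{eq:mu}
\mu>3\coth h .
\end{equation}
Extend $\theta$ harmonically to $\Sigma$, with $\theta=0$ on the bottom, or $\theta\to0$ at infinite depth. Let $q>0$ be such that $\log q+i\theta$ is holomorphic. We fix the units by requiring $\log q$ to have mean zero on the top. Set
\[
u+iv=qe^{i\theta},\qquad \frac{dZ}{dw}=q^{-1}e^{-i\theta},\qquad J=q^{-2}.
\]
Since $\Real dZ/dw>0$, the map $Z$ is conformal from $\R\times(-h,0)$ onto a domain in the vertical plane. This is the fluid domain, $w$ is the complex potential and $q$ is the speed. The function $J$ is even in $\xi$ and lies between two positive constants.

On the top, \eqref{eq:nek} says that $(\log q)_\xi=\theta_\zeta=A'/(3A)$. Hence $q^3=3gA$ for a constant $g>0$, and $q^2q_\xi=g\sin\theta$. This is Bernoulli's condition: the pressure $p=\mathrm{const}-q^2/2-g\Imag Z$ vanishes on the top. We define there the even function
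\begin{equation}\label{eq:V}
V=-\frac{p_\zeta}{q^2}=\frac{g\cos\theta}{q^3}-\theta'=\frac{\cos\theta}{3A}-\theta' .
\end{equation}

\begin{lem}\label{lem:V}
On the top we have $V>0$, $u'=Vv$ and $v=G(Vv)$.
\end{lem}
\begin{proof}
The pressure is superharmonic. If $h=\infty$ it tends to $+\infty$ with depth. If $h<\infty$ then $p_\zeta=-g/q<0$ on the bottom. In both cases its minimum is attained exactly on the top, and Hopf's lemma gives $V>0$. Next,
\[
u'=q_\xi\cos\theta-q\theta'\sin\theta=q\sin\theta\,\big(gq^{-3}\cos\theta-\theta'\big)=Vv .
\]
Finally, $v$ is harmonic and odd, vanishes on the bottom or at infinite depth, and satisfies $v_\zeta=u_\xi=Vv$ on the top.
\end{proof}

Now perturb the potential by $e^{\lambda t}\cos(ky)\,\Phi$ and displace the surface along its outer normal by $e^{\lambda t}\cos(ky)\,\eta$. Laplace's equation becomes
\begin{equation}\label{eq:helm}
\Phi_{\xi\xi}+\Phi_{\zeta\zeta}=k^2J\Phi\quad\text{in }\Sigma,
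\end{equation}
with $\Phi_\zeta=0$ on the bottom, or $\Phi$ bounded if $h=\infty$. Let $\phi$ be the trace of $\Phi$ on the top, and put $\DN_k\phi=\Phi_\zeta|_{\zeta=0}$. With $\ell$ the arc length and $\mathbf n$ the outer normal, the linearized kinematic and dynamic conditions are
\[
\lambda\eta+\partial_\ell(q\eta)=\partial_{\mathbf n}\Phi,\qquad
\lambda\phi+q\,\partial_\ell\phi=(\partial_{\mathbf n}p)\,\eta .
\]
Here $\partial_\ell=q\partial_\xi$ and $\partial_{\mathbf n}=q\partial_\zeta$. In terms of $\psi=q\eta$ and $\rho=J|_{\zeta=0}$, the conditions read
\begin{equation}\label{eq:lin}
D_\lambda\psi=\DN_k\phi,\qquad D_\lambda\phi=-V\psi,\qquad\text{where } D_\lambda=\partial_\xi+\lambda\rho .
\end{equation}
Growing modes are the non-zero solutions $(\phi,\psi)\in H^1\times H^1$ of \eqref{eq:lin} with $\lambda>0$. They are smooth by elliptic regularity.

\subsection{The index form}

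For $k\ge0$, the quadratic form of $\DN_k$ is
\begin{equation}\label{eq:E}
E_k[\phi]=\inf\Big\{\int_\Sigma\big(|\nabla\Phi|^2+k^2J\Phi^2\big)\ :\ \Phi\in H^1(\Sigma),\ \Phi|_{\zeta=0}=\phi\Big\}.
\end{equation}

\begin{lem}\label{lem:E}
The following statements hold for $\phi\in H^1$.
\begin{enumerate}
\item[(i)] $E_0[\phi]=\langle G\phi',\phi'\rangle\le\|\phi'\|\,\|\phi\|$, and $0\le E_k[\phi]-E_0[\phi]\le Ck\|\phi\|^2$, where $C$ depends only on $\sup J$. In particular $\DN_k:H^1\to L^2$ is bounded.
\item[(ii)] If $\phi\ne0$, then $E_k[\phi]$ is strictly increasing in $k\geq0$.
\item[(iii)] For $k>0$, the form $E_k$ depends analytically on $k^2J\in L^\infty(\Sigma)$. The derivative of $E_k[\phi]$ in the direction $f$ is $\int_\Sigma f\Phi^2$, where $\Phi$ is the minimizer in \eqref{eq:E}.
\end{enumerate}
\end{lem}
\begin{proof}
If $J$ is a constant $c$, the symbol of $\DN_k$ is $\omega\tanh(h\omega)$ with $\omega=(n^2+ck^2)^{1/2}$. This is a Lipschitz function of $\omega$, and $0\le\omega-|n|\le k\sqrt c$. As \eqref{eq:E} is monotone in $J$, (i) follows. For (ii), use the minimizer for the larger wave number as a competitor for the smaller one. For $k>0$ the problem is coercive, so its minimizer depends analytically on $k^2J$. The variation of the minimizer does not contribute to the derivative of the minimum, which gives (iii).
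\end{proof}

\begin{defn}
The \emph{index form} with wave number $k\ge0$ is
\[
Q_k[\phi]=\int_\T V^{-1}\phi'^2\,d\xi-E_k[\phi],\qquad\phi\in H^1 .
\]
We denote by $\io(k),\ie(k)$ its Morse indices, and by $\nuo(k),\nue(k)$ its nullities, on odd and on even functions.
\end{defn}

Odd and even functions are $Q_k$-orthogonal. By Lemma~\ref{lem:E}, $Q_k$ is a compact perturbation of a coercive form, so these four numbers are finite. Moreover $k\mapsto Q_k$ is norm continuous and strictly decreasing. The min-max principle therefore gives, for $K>0$,
\begin{equation}\label{eq:count}
\io(K)=\io(0)+\sum_{0\le k<K}\nuo(k),\qquad \ie(K)=\ie(0)+\sum_{0\le k<K}\nue(k).
\end{equation}
In particular, $Q_k$ is degenerate for only finitely many $k$ in each bounded interval.

\section{Spectral index and growing modes}

Here we attach an integer to each wave number and show that it controls $U(k)$. The properties (F1)--(F3) of the spectral flow are listed in Appendix~\ref{app:sf}.

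\begin{defn}
The \emph{spectral index} of the wave at the wave number $k\geq 0$ is
\[
\ispec(k)=\io(k)-\ie(k)+1 .
\]
\end{defn}

\subsection{A path of strongly indefinite forms}

Fix $k\ge0$. For $\lambda\ge0$ and $\sigma\in[0,1]$, define on $H^1$
\[
B_{\lambda,\sigma}[\phi,\chi]=\langle V^{-1}D_\lambda\phi,\,RD_\lambda\chi\rangle+\sigma E_k[\phi,R\chi].
\]
This form is symmetric because $V$ and $J$ are even. With respect to the splitting into odd and even functions,
\begin{equation}\label{eq:split}
B_{0,1}=Q_k^{\mathrm o}\oplus(-Q_k^{\mathrm e}).
\end{equation}

\begin{lem}\label{lem:ker}
The kernel of $B_{\lambda,1}$ is isomorphic to the solution space of \eqref{eq:lin}. There is $\Lambda>0$ such that $B_{\lambda,\sigma}$ is non-degenerate for all $\lambda\ge\Lambda$ and $\sigma\in[0,1]$.
\end{lem}
\begin{proof}
Since $\rho$ is even, $RD_\lambda=D_\lambda^*R$, where $D_\lambda^*=-\partial_\xi+\lambda\rho$. Put $\psi=-V^{-1}D_\lambda\phi$. Then $\phi\in\ker B_{\lambda,\sigma}$ if and only if $D_\lambda\psi=\sigma\DN_k\phi$ in the sense of distributions, and in that case $\psi\in H^1$. This proves the first claim.

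For $f\in H^1$ we have $\langle D_\lambda f,f\rangle=\lambda\int\rho f^2$. Hence $\lambda\|f\|\le C\|D_\lambda f\|$, and then also $\|f'\|\le C\|D_\lambda f\|$. If $\lambda\ge1$ and $\phi\in\ker B_{\lambda,\sigma}$, it follows that
\[
\lambda\|\psi\|\le C\|\DN_k\phi\|\le C\|\phi\|_{H^1}\le C\|D_\lambda\phi\|\le C\|\psi\|,
\]
with constants independent of $\lambda$ and $\sigma$. For large $\lambda$ this forces $\psi=0$ and $\phi=0$.
\end{proof}

As a reference we take the form
\[
B_*[\phi,\chi]=\langle V^{-1}\phi',R(\chi')\rangle-\langle\phi,R\chi\rangle .
\]
It is coercive on odd functions, and $-B_*$ is coercive on even functions. Its compact perturbations form an affine space of Fredholm forms, which contains every $B_{\lambda,\sigma}$. For a non-degenerate $B$ in this space, let $\ind B$ be the spectral flow of the segment from $B$ to $B_*$. By (F1), any path in this space from $B$ to a non-degenerate $\widetilde B$ has spectral flow $\ind B-\ind\widetilde B$.

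\subsection{Reduction to constant coefficients and the instability criterion}

\begin{lem}\label{lem:end}
We have $\ind B_{\Lambda,1}=-1$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:ker}, $\ind B_{\Lambda,1}=\ind B_{\Lambda,0}$. For any positive even functions $V$ and $\rho$, the operator $D_\Lambda:H^1\to L^2$ is an isomorphism, so $B_{\Lambda,0}$ is non-degenerate. So is $B_*$. We may therefore deform $V$ and $\rho$ linearly to the constant $1$ without changing the spectral flow of the segment between these two forms.

For $V=\rho=1$, the segment splits over the constants and the planes $P_n=\operatorname{span}(\cos n\xi,\sin n\xi)$, $n\ge1$. On $P_n$, the form $B_{\Lambda,0}$ is the pull-back of $\langle f,Rf\rangle$ by the automorphism $D_\Lambda$. Hence it has one positive and one negative direction, as does $B_*$, and $P_n$ contributes nothing. For $n>\Lambda$, every form of the segment is positive on $\sin n\xi$ and negative on $\cos n\xi$. Thus the segment is non-degenerate on the closed sum of these planes. On the constants it goes from positive to negative, which contributes $-1$.
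\end{proof}

\begin{prop}\label{prop:crit}
For every $k\ge0$ we have $U(k)\ge\ispec(k)-\nue(k)$. If $Q_k$ is non-degenerate, then $\ispec(k)$ is the spectral flow of $(B_{\lambda,1})_{0\le\lambda\le\Lambda}$, and
\[
U(k)\ge|\ispec(k)| .
\]
\end{prop}
\begin{proof}
Suppose that $Q_k$ is non-degenerate. By \eqref{eq:split} and (F2), $\ind B_{0,1}=\io(k)-\ie(k)$. By Lemma~\ref{lem:end}, the spectral flow of the path is $\ispec(k)$. The inequality follows from (F3) and Lemma~\ref{lem:ker}.

In the general case we may assume that $U(k)<\infty$, so that $B_{\lambda,1}$ is non-degenerate for small $\lambda>0$. For small $\varepsilon>0$ let $B^+=B_{0,1}+\varepsilon\|\cdot\|^2$. This form is non-degenerate, and all its eigenvalues issuing from $\ker B_{0,1}$ are positive. By (F3), \eqref{eq:split} and (F2), for small $\lambda>0$,
\[
\ind B_{\lambda,1}\ge\ind B^+=\io(k)-\ie(k)-\nue(k).
\]
The spectral flow over $[\lambda,\Lambda]$ is thus at least $\ispec(k)-\nue(k)$, and we conclude as before.
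\end{proof}

\section{Index estimates and proofs of the main results}

For the flat surface, $Q_k$ acts in the same way on $\cos n\xi$ and on $\sin n\xi$, so $\ispec(k)=0$ for all $k>0$. We show that this balance between the two parities fails near the highest wave, and then that it can hold only at finitely many points of the branch.

\subsection{The index form on even functions}

\begin{lem}\label{lem:even}
For every Stokes wave,
\begin{equation}\label{eq:even}
\ie(0)=0,\qquad\nue(0)=2 .
\end{equation}
The same holds on the analytic curve of {\rm(B2)} for $s\le0$ close to $0$, with $V$ and $J$ defined by the same formulas.
\end{lem}
\begin{proof}
The map $\phi\mapsto f=V^{-1/2}\phi'$ sends the even functions of $H^1$ onto the odd functions of $L^2$, and its kernel consists of the constants. By Lemma~\ref{lem:E}(i),
\[
Q_0[\phi]=\|f\|^2-\langle Tf,f\rangle,\qquad T=V^{1/2}GV^{1/2}.
\]
As an operator on $L^2(0,\pi)$, $T$ is compact, self-adjoint and non-negative, and it improves positivity by Lemma~\ref{lem:G}. By the Perron--Frobenius theorem \cite[Theorem XIII.43]{RS78}, its largest eigenvalue is simple and has a positive eigenfunction. By Lemma~\ref{lem:V}, $V^{1/2}v$ is an eigenfunction with eigenvalue $1$. It has one sign on $(0,\pi)$, so it is not orthogonal to the positive eigenfunction. Hence the largest eigenvalue is $1$, which proves \eqref{eq:even}.

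For small $s<0$ we still have $V>0$ and $v=G(Vv)$, while $v<0$ on $(0,\pi)$. The argument is unchanged. For $s=0$ we have $V=\coth h$, and we use $\sin\xi$ in place of $v$.
\end{proof}

\subsection{The index form on odd functions}

The next lemma is a quantitative form of Plotnikov's phenomenon. Its proof needs no information on the shape of the limiting crest.

\begin{lem}\label{lem:odd}
Every Stokes wave satisfies $\io(0)\ge\frac1{200}\log\mu-C$, where $C$ depends only on $h$.
\end{lem}
\begin{proof}
\underline{Step 1}. We bound the logarithmic average of $\theta$. Let $f=A'/(3A)$. For $n\geq1$ we have $\int_0^\pi\frac12\cot(\xi/2)\sin n\xi\,d\xi=\pi/2$, and $\sum_{n\geq1} n^{-1}\sin n\xi=(\pi-\xi)/2$ on $(0,\pi)$. Since $\theta\le G_\infty f$ by Lemma~\ref{lem:G},
\[
\int_0^\pi\tfrac12\cot(\xi/2)\,\theta\,d\xi\le\int_0^\pi\frac{\pi-\xi}2\,f\,d\xi\le\frac\pi6\log\frac{A(\pi)}{A(0)}\le\frac\pi6\log(1+\pi\mu).
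\]
Together with \eqref{eq:mu}, this gives
\begin{equation}\label{eq:avg}
\int_0^1\theta\,\frac{d\xi}\xi\le\frac\pi6\log\mu+C .
\end{equation}
Let $r_0=\min(1,h)$; we may assume $\mu r_0>1$. In the variable $\tau=\log\xi$, the interval $[-\log\mu,\log r_0]$ contains $\lfloor\log(\mu r_0)/100\rfloor$ non-overlapping intervals of length $100$. Call such an interval \emph{good} if the $\tau$-average of $\theta$ over it is at most $\pi/3$. By \eqref{eq:avg}, at most $\frac1{200}\log\mu+C$ of them are not good. So the number $m$ of good intervals is at least $\frac1{200}\log\mu-C$.

\underline{Step 2}. For $\Psi\in H^1(\Sigma)$ with trace $\psi$ on the top, put
\[
\mathcal P[\Psi]=\int_\Sigma|\nabla\Psi|^2-\int_\T V\psi^2 .
\]
Given a good interval $I$, let $\chi(\tau)=\min\{1,\operatorname{dist}(\tau,\R\setminus I)\}$ and $\Psi(w)=\chi(\log|w|)$. This function is even in $\xi$, is supported in a half annulus around the crest, and vanishes on the bottom. Its Dirichlet integral is $\pi\int\chi'^2=2\pi$.

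For $\xi\ge1/\mu$ we have $A\le2\xi$. Since $\cos\theta\ge1-2\theta/\pi$, the average of $\cos\theta$ over $I$ is at least $1/3$. By \eqref{eq:V} and an integration by parts,
\[
\int_\T V\psi^2=2\int_0^\pi\Big(\frac{\cos\theta}{3A}\,\psi^2+\theta\,(\psi^2)'\Big)d\xi
\ \ge\ \frac13\Big(\frac{100}3-2\Big)-\pi\ >\ 2\pi .
\]
Thus $\mathcal P[\Psi]<0$. The half annuli do not overlap, so $\mathcal P$ is negative definite on the $m$-dimensional span of these functions.

\underline{Step 3}. In this span consider the subspace where $\int_\T V\psi=0$. It has dimension at least $m-1$. For $\Psi$ in it, let $\phi\in H^1$ be the odd function with $\phi'=V\psi$. Expanding in Fourier series, $\int_\Sigma|\nabla\Psi|^2$ is at least $\langle G^{-1}\psi_0,\psi_0\rangle$, where $\psi_0$ is $\psi$ minus its mean. Hence
\[
2\langle\phi',\psi\rangle\le\langle G\phi',\phi'\rangle+\int_\Sigma|\nabla\Psi|^2 .
\]
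It follows that $Q_0[\phi]=\int V\psi^2-\langle G\phi',\phi'\rangle\le\mathcal P[\Psi]$, which is negative for $\Psi\ne0$. Therefore $\io(0)\ge m-1$.
\end{proof}

\subsection{Analytic continuation along the branch}

\begin{defn}
The \emph{defect} of a wave is
\[
d=\io(0)+\nuo(0)+\sum_{k>0}\big(\nuo(k)-\nue(k)\big)^+\ \in\{0,1,\dots,\infty\}.
\]
\end{defn}

\begin{lem}\label{lem:defect}
If a Stokes wave has $d\ge2$, then $U(k)\ge1$ for all $k$ in a non-empty open subinterval of $(0,\infty)$. If $d=\infty$, there is a sequence of such intervals tending to infinity.
\end{lem}
\begin{proof}
By \eqref{eq:count} and \eqref{eq:even}, for $K>0$,
\[
\ispec(K)=\io(0)+\nuo(0)-1+\sum_{0<k<K}\big(\nuo(k)-\nue(k)\big).
\]
If $d\ge2$, then either $\ispec(K)\ge1$ for all small $K>0$, or $\ispec$ jumps at some positive wave number and so is non-zero on one side of it. If $d=\infty$, there are infinitely many jumps, and they tend to infinity. In each case we apply Proposition~\ref{prop:crit}.
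\end{proof}

The following proposition connects different amplitudes. In it, a subscript $s$ marks the objects built from $(V_s,J_s)$.

\begin{prop}\label{prop:cont}
Let $I$ be an open interval and let $s\mapsto(V_s,J_s)\in C(\T)\times L^\infty(\Sigma)$ be real analytic on $I$. Assume that for each $s$ these functions are even in $\xi$, have positive lower bounds, and satisfy \eqref{eq:even}. Let $M$ be an integer. If $\{s:d_s\le M\}$ has an accumulation point in $I$, then $d_s\le M$ for all $s\in I$.
\end{prop}
\begin{proof}
We show that the degenerate wave numbers move along analytic curves which cannot escape to infinity, and that the even ones cannot reach zero either. We then count the odd curves that do not coincide with even ones. The symbol $\bullet$ stands for either parity.

\underline{Step 1}. \emph{Local structure.} Let $s_*\in I$, $k_*>0$ and $m=\nu^\bullet_{s_*}(k_*)$. We claim that there are analytic functions $\gamma_1,\dots,\gamma_m$ near $s_*$, equal to $k_*$ at $s_*$, such that
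\begin{equation}\label{eq:local}
\nu^\bullet_s(k)=\#\{j:\gamma_j(s)=k\}\qquad\text{for $(s,k)$ near $(s_*,k_*)$.}
\end{equation}
This is clear if $m=0$. Otherwise, take the Schur complement of $Q^\bullet_{s,k}$ onto the kernel at $(s_*,k_*)$. It is a symmetric $m\times m$ matrix $S(s,k)$, analytic in $(s,k)$, with nullity $\nu^\bullet_s(k)$ and $S(s_*,k_*)=0$. Its $k$-derivative at $(s_*,k_*)$ is the restriction to that kernel of
\begin{equation}\label{eq:dk}
\partial_kQ_{s,k}[\phi]=-2k\int_\Sigma J_s\Phi^2 .
\end{equation}
So $\partial_kS$ is negative definite near $(s_*,k_*)$. Consequently, the order of each real zero of $\det S(s,\cdot)$ equals the nullity there. For $s$ near $s_*$, the matrix passes from positive definite to negative definite as $k$ crosses a small interval around $k_*$, so these orders add up to $m$.

The Weierstrass polynomial of $\det S$ in the variable $k$ thus has degree $m$ and only real roots. By Rellich's theorem, a monic polynomial with only real roots, whose coefficients are analytic in one real parameter, has roots that can be labelled analytically; see \cite{AKLM98}. This proves \eqref{eq:local}.

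\underline{Step 2}. \emph{Curves.} By a \emph{curve} we mean an analytic function $\gamma:I_\gamma\to(0,\infty)$, on an open subinterval of $I$, such that $Q_{s,\gamma(s)}$ is degenerate for all $s\in I_\gamma$, and which has no proper extension of this kind. By the identity theorem, each germ of a curve is the germ of one of the functions in Step 1, for one parity or both. Conversely, each of those functions extends to a unique curve.

The number of $j$ in \eqref{eq:local} for which $\gamma_j$ has the germ of $\gamma$ is locally constant along $\gamma$, hence constant. Call it $\nu^\bullet(\gamma)$. Then
\begin{equation}\label{eq:mult}
\nu^\bullet_s(k)=\sum_{\gamma:\ \gamma(s)=k}\nu^\bullet(\gamma)\qquad(s\in I,\ k>0).
\end{equation}
At an endpoint of $I_\gamma$ that lies in $I$, the function $\gamma$ has no cluster value in $(0,\infty)$, because Step 1 would extend it.

\underline{Step 3}. \emph{Ends of curves.} Let $I'\subset I$ be a compact interval. Constants in this step depend on $I'$, but not on the curve. Outside a discrete set of parameters, the kernel of $Q_{s,\gamma(s)}$ has locally constant dimension and therefore varies smoothly. Differentiating, we find at such parameters
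\begin{equation}\label{eq:hf}
\partial_sQ_{s,k}[\phi]+\gamma'(s)\,\partial_kQ_{s,k}[\phi]=0,\qquad k=\gamma(s),\quad 0\neq\phi\in\ker Q_{s,k}.
\end{equation}
Suppose that $s\in I'$ and $k\ge1$, and put $e=E_{s,k}[\phi]=\int V_s^{-1}\phi'^2$. By Lemma~\ref{lem:E}(iii), $|\partial_sQ_{s,k}[\phi]|\le Ce$. By Lemma~\ref{lem:E}(i), $e\le C\sqrt e\,\|\phi\|+Ck\|\phi\|^2$, so $e\le Ck\|\phi\|^2$. The trace inequality gives
\[
\|\phi\|^2\le C\|\Phi\|_{L^2(\Sigma)}\|\Phi\|_{H^1(\Sigma)}\le C\|\Phi\|_{L^2(\Sigma)}\sqrt e .
\]
Hence $e\le Ck^2\|\Phi\|_{L^2(\Sigma)}^2$. By \eqref{eq:dk} and \eqref{eq:hf}, $|\gamma'|\le C\gamma$ wherever $\gamma\ge1$. Integrating,
\begin{equation}\label{eq:growth}
\gamma(s)\le C\max\{\gamma(s'),1\}\qquad\text{for all }s,s'\in I'\cap I_\gamma .
\end{equation}
Since $I'$ is arbitrary, a curve can end inside $I$ only by tending to $0$.

Next fix $s_*\in I'$. By \eqref{eq:even}, $Q^{\mathrm e}_{s_*,0}$ is coercive on a subspace of codimension two. By Lemma~\ref{lem:E}(i), so is $Q^{\mathrm e}_{s,k}$ for $(s,k)$ near $(s_*,0)$. Thus $\ie_s(k)+\nue_s(k)\le2$ there. On the other hand, $\ie_s(k)\ge2$ for $k>0$, by \eqref{eq:count} and \eqref{eq:even}. By compactness there is $\delta>0$ such that
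\begin{equation}\label{eq:delta}
\nue_s(k)=0\qquad\text{for }s\in I',\ 0<k\le\delta .
\end{equation}
It follows that every curve with $\nue(\gamma)>0$ is defined on the whole of $I$.

\underline{Step 4}. \emph{Counting.} For $0<K\le\infty$ put
\[
\Delta_K(s)=\io_s(0)+\nuo_s(0)+\sum_{\gamma:\ \gamma(s)<K}\big(\nuo(\gamma)-\nue(\gamma)\big)^+,
\]
where only the curves defined at $s$ are counted. By \eqref{eq:mult}, $d_s\le\Delta_\infty(s)$. For finite $K$, \eqref{eq:count} and \eqref{eq:mult} give
\[
\Delta_K(s)=\io_s(K)-\sum_{\gamma:\ \gamma(s)<K}\min\{\nuo(\gamma),\nue(\gamma)\}.
\]
The curves that contribute to the last sum are defined on all of $I$, and none of them can cross the level $K$ while $Q_{s,K}$ is non-degenerate. Therefore
\begin{equation}\label{eq:const}
\text{$\Delta_K$ is constant near $s_*$ whenever $Q_{s_*,K}$ is non-degenerate.}
\end{equation}
For each $s_*$ this applies to arbitrarily large $K$.

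Let $s_0$ be an accumulation point of $\{s:d_s\le M\}$, and let $I'\subset I$ be a compact interval with $s_0$ in its interior. Choose $K$ with $Q_{s_0,K}$ non-degenerate. By Step 1 and compactness, if $s\ne s_0$ is close to $s_0$, then no two distinct curves take the same value in $[\delta,K]$ at $s$. Together with \eqref{eq:mult} and \eqref{eq:delta}, this yields $\Delta_K(s)\le d_s$ for such $s$. By \eqref{eq:const}, $\Delta_K(s_0)\le M$. Letting $K\to\infty$, we get $\Delta_\infty(s_0)\le M$.

Now consider the curves with $\nuo(\gamma)>\nue(\gamma)$ whose domains meet $I'$. At most $M$ of them are defined at $s_0$. Each of the others tends to $0$ at the endpoint of its domain that faces $s_0$, and this endpoint lies in $I'$. By \eqref{eq:growth}, all these curves are bounded on $I'$ by one constant $K_0$. So $\Delta_\infty=\Delta_K$ on $I'$ for every $K>K_0$, and \eqref{eq:const} shows that $\Delta_\infty$ is constant on $I'$. Hence $d_s\le\Delta_\infty(s_0)\le M$ on $I'$. As $I'$ can be taken arbitrarily large, the proof is complete.
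\end{proof}

\subsection{Proofs of Theorems \ref{thm:1} and \ref{thm:2}}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $d_s$ be the defect of $(\mu_s,\theta_s)$. For an integer $M\geq 1$ put
\[
S_M=\{s\ge0:d_s\le M\}.
\]
Since $d_s\ge\io_s(0)$, Lemma~\ref{lem:odd} and (B3) show that $S_M$ is bounded.

By \eqref{eq:V}, $V\in C(\T)$ depends analytically on $(\mu,\theta)\in\R\times C^{1,1/2}(\T)$. So does $J\in L^\infty(\Sigma)$, because $\log J$ is a bounded linear function of $\theta$. By (B2) and Lemma~\ref{lem:even}, Proposition~\ref{prop:cont} applies in a local parameter near every point of the branch, including $s=0$.

The set of accumulation points of $S_M$ is therefore open in $[0,\infty)$. It is also closed and bounded, so it is empty. Thus $S_M$ is finite. By Lemma~\ref{lem:defect}, the first assertion holds outside the finite set $S_1$, and the second holds outside the countable set $\bigcup_MS_M$.
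\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
By Proposition~\ref{prop:crit} and Lemma~\ref{lem:even},
\[
U(0)\ge\ispec(0)-\nue(0)=\io(0)-1 .
\]
The conclusion follows from Lemma~\ref{lem:odd}.
\end{proof}

\appendix

\section{On the spectral flow}\label{app:sf}

A bounded symmetric form on a real Hilbert space is \emph{Fredholm} if the self-adjoint operator representing it is Fredholm. The spectral flow is an integer attached to every norm continuous path of such forms with non-degenerate ends. We use the following standard properties; see \cite{Phi96,FPR99}.
\begin{itemize}
\item[\bf(F1)] It is additive under concatenation, vanishes on paths of non-degenerate forms, and is invariant under homotopies that keep the ends non-degenerate.
\item[\bf(F2)] It is additive under direct sums and changes sign when the forms are replaced by their negatives. For a path of forms of finite Morse index, it is the initial Morse index minus the final one.
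\item[\bf(F3)] Let $B$ be a Fredholm form of nullity $m$. There are $r>0$ and a neighborhood of $B$ in which the spectrum of the representing operators in $[-r,r]$ consists of exactly $m$ eigenvalues, counted with multiplicity. The spectral flow of a path in this neighborhood is the number of these eigenvalues that are negative at the start, minus the number that are negative at the end. In particular, the absolute value of the spectral flow of any path is at most the sum of the nullities along it.
\end{itemize}

\section{On the global branch}\label{app:branch}

The existence of a global continuum of Stokes waves is classical \cite{KN78}, and the analytic path in deep water was constructed in \cite{BDT00}. For completeness we check (B1)--(B3) for every $h$. We use \cite[Theorems 9.1.1 and 9.2.2]{BT03}, with the compactness hypothesis in the form given in \cite{CSV16}.

\begin{thm}[Dancer, Buffoni--Toland]
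Let $X$ be a Banach space and let $\mathcal O\subset\R\times X$ be an open set containing $\R\times\{0\}$. Let $F:\mathcal O\to X$ be real analytic, with $F(\mu,0)=0$ and $\partial_\theta F$ Fredholm of index zero. Assume that $\mathcal O$ is the union of an increasing sequence of closed bounded sets $\mathcal O_j$, each meeting $F^{-1}(0)$ in a compact set. Assume that $\ker\partial_\theta F(\mu_0,0)$ is spanned by $\vartheta\neq0$, that the Crandall--Rabinowitz transversality condition holds, and that $\mu$ is not constant on the local bifurcating curve. Let $\mathcal K\subset X$ be a closed convex cone such that
\begin{enumerate}
\item[(a)] the half of the local curve with initial direction $\vartheta$ lies in $\R\times\mathcal K$;
\item[(b)] a non-zero element of $\mathcal K\cap\ker\partial_\theta F(\mu,0)$ exists only for $\mu=\mu_0$, and is a positive multiple of $\vartheta$;
\item[(c)] if $F(\mu,\theta)=0$ and $\theta\in\mathcal K\setminus\{0\}$, then $\theta$ is an interior point of $\mathcal K$.
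\end{enumerate}
Then this half curve extends to a continuous path $(\mu_s,\theta_s)_{s\ge0}$ of zeros of $F$, with $\theta_s\in\mathcal K\setminus\{0\}$ for $s>0$. The path has a local analytic reparametrization at each point, and for each $j$ it lies outside $\mathcal O_j$ for all large $s$.
\end{thm}

Let $X$ be the space of odd functions in $C^{1,1/2}(\T)$, and let $\mathcal K$ consist of those that are non-negative on $[0,\pi]$. Put
\[
a=1+\mu\int_0^\xi\sin\theta,\qquad \mathcal O=\{\max|\theta|<\pi/2,\ \min a>0\},\qquad F(\mu,\theta)=\theta-G\Big(\frac{\mu\sin\theta}{3a}\Big).
\]
Define $\mathcal O_j$ by $|\mu|+\|\theta\|_X\le j$, $|\theta|\le\pi/2-1/j$ and $a\ge1/j$. Since $G$ gains one derivative in H\"older spaces, the Fredholm and compactness hypotheses hold.

The linearization at $\theta=0$ is $1-\mu G/3$. This gives (b) and transversality, with $\mu_0=3\coth h$ and $\vartheta=\sin\xi$. As $\sin\xi$ is interior to $\mathcal K$, (a) holds. By Lemma~\ref{lem:G}, a zero of $F$ with $\theta\in\mathcal K\setminus\{0\}$ has $\mu>0$ and $\theta\ge c\sin\xi$ on $(0,\pi)$. So it is a Stokes wave, and (c) holds. By \eqref{eq:mu}, $\mu$ is not constant on the local curve. The theorem now yields (B1) and (B2).

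Finally, consider the Stokes waves with $\mu\le M$. For them $|\sin\theta/(3A)|\le M/3$, so \eqref{eq:nek} bounds $\theta$ first in $C^{1/2}$ and then in $X$. Also $a\ge1$. By Lemma~\ref{lem:V}, $u=q\cos\theta$ increases on $[0,\pi]$, whence
\[
\cos\theta\ge q_c/q=(\mu A)^{-1/3}\ge(1+\pi M)^{-1/3}.
\]
All these waves therefore lie in a single $\mathcal O_j$, and (B3) follows.

\end{document}
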